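\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\def\ma{\mathbb}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\kiss}{\operatorname{kiss}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Kissing Numbers in Every Genus]
{Kissing Numbers of Closed Hyperbolic Surfaces of Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that for every $g\geq 2$ there is a closed hyperbolic surface of genus $g$ with at least $cg^{4/3}/\log g$ shortest closed geodesics, where $c>0$ is absolute. The exponent $4/3$ was obtained by P. Schmutz Schaller along a sparse sequence of genera. We begin with his congruence surfaces and pass to an arbitrary genus by a surgery that does not change the systole. As applications we treat surfaces with systole of prescribed size and surfaces with cusps.
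\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Kissing numbers originate in the problem of the thirteen spheres, discussed by Newton and Gregory. For a Euclidean lattice, the kissing number counts the minimal vectors, or equivalently the shortest homotopy classes of closed curves on a flat torus. Now let $X$ be a closed, connected, orientable hyperbolic surface. A shortest closed geodesic of $X$ is called a {\em systole}. We write $\sys(X)$ for its length, and the {\em kissing number} $\kiss(X)$ is the number of unoriented systoles. Let $K(g)$ be the largest kissing number in genus $g$.

The study of $K(g)$ was started by P. Schmutz Schaller. He proved that a surface on which $\sys$ has a local maximum has at least $6g-5$ systoles \cite{Sch93}, so that $K(g)\geq 6g-5$ for all $g$. Afterwards, by means of principal congruence subgroups, he showed that $K(g)\geq g^{4/3-\varepsilon}$ for infinitely many $g$ \cite{Sch97}. C. D\'oria, E.M.S. Freire and P.G.P. Murillo \cite{DFM24} carried this construction to higher dimensions.

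In the opposite direction, H. Parlier \cite{Par13} proved that $K(g)\leq Cg^2/\log g$. His bound was extended to surfaces with cusps by F. Fanoni and H. Parlier \cite{FanPar15}, and to closed hyperbolic manifolds by M. Fortier Bourque and B. Petri \cite{ForPet22}.

Congruence surfaces also have long systoles. P. Buser and P. Sarnak \cite{BusSar94} found that they satisfy $\sys(X)\geq \frac43\log g-C$; see also \cite{KSV07}. However, the principal congruence subgroups of a fixed group defined over ${\ma Q}$ give only about $x^{1/3}$ genera up to $x$. Logarithmic bounds for the systole in every genus, with smaller constants, were given by M. Liu and B. Petri \cite{LiuPet23} and by M.G. Katz and S. Sabourau \cite{KatSab25}. For the kissing number there is a further difficulty: it depends on exact equalities between lengths, and an arbitrarily small change of the metric may destroy them. The only lower bounds for $K(g)$ in every genus that we know from the literature are linear in $g$.

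The purpose of this paper is to show that the exponent $4/3$ holds in every genus. We prove that there is $c>0$ such that
\[
K(g)\geq c\,\frac{g^{4/3}}{\log g}\qquad\text{for all } g\geq 2.
\]

The construction is as follows. We cut a congruence surface along one of its systoles, of length $L$, and we keep the metric of the resulting piece intact. Each boundary curve is then closed with a surface with one hole, which we call a cap. We show that any closed surface with systole at least $L\geq 24$ gives a cap of the same genus, with no loss in $L$. A consequence is that the genera of such surfaces are closed under addition. A theorem of L.K. Hua on the Waring--Goldbach problem then provides caps of every genus beyond a constant times $e^{3L/4}$. Comparing hyperbolic metrics through the Schwarz lemma in order to control systoles is an idea of R. Brooks \cite{Bro99}, and connected sums are a familiar way of filling in genera in Riemannian systolic geometry.

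In the last section we obtain the corresponding bound when the size of the systole is prescribed, and we allow up to $g^{1/3}$ cusps. We do not determine the order of growth of $K(g)$; a gap remains between our bound and Parlier's.

\section{The arithmetic case}\label{S2}

All surfaces are connected and orientable. For the basic geometry of hyperbolic surfaces we refer to \cite{Bus92}. We will use that a systole of a closed surface is simple, and that a homotopy class of paths with fixed endpoints contains only one geodesic. The symbols $C_1,C_2,\ldots$ denote positive absolute constants.

In this section we review the surfaces of \cite{BusSar94} and \cite{Sch97}. We give proofs because we need one such surface at every scale. Let $B$ be the quaternion algebra over ${\ma Q}$ ramified exactly at $2$ and $3$, let ${\mathcal O}$ be a maximal order of $B$ and let ${\mathcal O}^1$ be its group of elements of reduced norm $1$. Then $\Gamma:={\mathcal O}^1/\{\pm1\}$ is a cocompact Fuchsian group of coarea $2\pi/3$ \cite[Chapters 38 and 39]{Voi21}. For an integer $N\geq 3$, let $\Gamma(N)$ be the image in $\Gamma$ of $\{x\in{\mathcal O}^1\mid x-1\in N{\mathcal O}\}$. We set
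\[
X_N:=\Gamma(N)\backslash{\ma H},\qquad d_N:=[\Gamma:\Gamma(N)],\qquad
L_N:=2\arccosh\frac{N^2-2}{2}.
\]
Since $e^{L_N/4}=\big(N+\sqrt{N^2-4}\big)/2$, we have
\begin{equation}\label{Eq2.1}
N-1\leq e^{L_N/4}\leq N.
\end{equation}

\begin{proposition}\label{P2.1}
The quotient $X_N$ is a closed hyperbolic surface of genus $g_N=1+d_N/6$ with $\sys(X_N)\geq L_N$. We have $N^3/3\leq d_N\leq N^3$. If $p\geq 5$ is prime, then $g_p=1+(p^3-p)/12$.
\end{proposition}

\begin{proof}
Let $x\in{\mathcal O}^1$, $x\neq 1$, with $x-1\in N{\mathcal O}$. The integer $\nrd(x-1)=2-\trd x$ is divisible by $N^2$, and it is nonzero because $B$ is a division algebra. Hence $|\trd x|\geq N^2-2$. So $x$ is hyperbolic, with translation length at least $L_N$. The formula for $g_N$ follows from the Gauss--Bonnet theorem.

For each prime $p$, the order ${\mathcal O}_p$ contains the ring of integers of the unramified quadratic extension of ${\ma Q}_p$. Thus $\nrd({\mathcal O}_p^{\ast})={\ma Z}_p^{\ast}$ and $\nrd(1+p^a{\mathcal O}_p)=1+p^a{\ma Z}_p$ for $a\geq 1$. By strong approximation \cite[Chapter 28]{Voi21}, the image of ${\mathcal O}^1$ modulo $N$ is the kernel of the surjection $\nrd\colon({\mathcal O}/N{\mathcal O})^{\ast}\to({\ma Z}/N{\ma Z})^{\ast}$. As $-1\not\equiv 1 \bmod N$, this gives
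\[
d_N=\frac{N^3}{2}\prod_{p\mid N,\ p\geq 5}\Big(1-\frac1{p^2}\Big)
\prod_{p\mid N,\ p\leq 3}\Big(1+\frac1p\Big),
\]
and the remaining assertions follow.
\end{proof}

Let $m(N)$ be the number of conjugacy classes of primitive hyperbolic elements of $\Gamma$ with trace $\pm N$. Take such an element $y$, with the sign chosen so that $\trd y=N$. Then
\[
-y^2=1-Ny\quad\text{and}\quad \trd(-y^2)=2-N^2.
\]
Thus $y^2$ belongs to $\Gamma(N)$ and has translation length $L_N$. In particular $\sys(X_N)=L_N$ whenever $m(N)>0$.

The centralizer of $y^2$ in $\Gamma$ is $\langle y\rangle$, and $y\notin\Gamma(N)$ because $N<N^2-2$. Hence the $\Gamma$--class of $y^2$ breaks into $[\Gamma:\Gamma(N)\langle y\rangle]=d_N/2$ classes of $\Gamma(N)$. A hyperbolic element has only one square root in $\operatorname{PSL}_2({\ma R})$, so different classes of $y$ give different classes of $y^2$. An unoriented systole corresponds to two classes of $\Gamma(N)$. Therefore
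\[
\kiss(X_N)\geq \frac{m(N)d_N}{4}\geq \frac{m(N)N^3}{12}.
\]

By the prime geodesic theorem \cite{Hej83}, the number of primitive hyperbolic classes of $\Gamma$ with translation length at most $t$ is asymptotic to $e^t/t$. In terms of traces, $\sum_{N\leq T}m(N)\sim T^2/(2\log T)$. Hence for $T$ large some $N$ with $T<N\leq 2T$ satisfies $m(N)\geq T/\log T\geq N/(2\log N)$. The squaring of $y$ comes from \cite{Sch97}, and an average of multiplicities is also used in \cite{DFM24}. We arrive at the following form of Schmutz Schaller's result.

\begin{theorem}[cf. Schmutz Schaller \cite{Sch97}]\label{T2.2}
For every sufficiently large real number $T$ there is an integer $N$ with $T<N\leq 2T$ such that
\[
\sys(X_N)=L_N\quad\text{and}\quad \kiss(X_N)\geq\frac{N^4}{24\log N}.
\]
\hfill\qed
\end{theorem}

\begin{example}\label{E2.3}
Neither $2$ nor $3$ splits in ${\ma Q}(\sqrt{21})$, so ${\mathcal O}^1$ contains an element of trace $5$. It is primitive, since a proper power of a hyperbolic element has trace at least $7$ in absolute value. Thus $X_5$ has genus $11$ and $\sys(X_5)=2\arccosh(23/2)$.
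\end{example}

We will also need that a short curve meets few of the systoles.

\begin{lemma}\label{L2.4}
Assume that $\sys(X_N)=L_N$ and let $\nu$ be a closed geodesic of $X_N$ of length $\ell$. The proportion of the systoles of $X_N$ that meet $\nu$ is at most $C_1(L_N+1)(\ell+1)/d_N$.
\end{lemma}

\begin{proof}
Since $\Gamma$ is discrete and cocompact, there is $C_1$ such that for all $z,z'\in{\ma H}$ at most $C_1$ elements $\sigma\in\Gamma$ satisfy $d(\sigma z,z')\leq 1$. The same bound holds for the action of $G:=\Gamma/\Gamma(N)$ on $X_N$.

Let $\delta$ be a systole. Mark at most $L_N+1$ points on $\delta$ and at most $\ell+1$ points on $\nu$, so that every point of either curve is within $1/2$ of a marked point of that curve. If $\sigma\delta$ meets $\nu$, then $\sigma$ moves a marked point of $\delta$ to within $1$ of a marked point of $\nu$. This happens for at most $C_1(L_N+1)(\ell+1)$ elements $\sigma\in G$. Since $G$ permutes the systoles, the result follows by summing over $\delta$.
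\end{proof}

\section{Surfaces with geodesic boundary}\label{S3}

Let $P$ be a hyperbolic surface with geodesic boundary. By a {\em returning arc} we mean a geodesic arc in $P$, not contained in $\partial P$, whose two endpoints lie on the same component of $\partial P$.

\begin{definition}\label{D3.1}
An {\em $L$--piece} is a compact hyperbolic surface with nonempty geodesic boundary such that
\begin{enumerate}
\item[(a)] every boundary component has length $L$,
\item[(b)] every closed geodesic has length at least $L$,
\item[(c)] every returning arc has length at least $L/2$.
\end{enumerate}
An {\em $L$--cap} is an $L$--piece with connected boundary.
\end{definition}

\begin{proposition}\label{P3.2}
Let $X$ be a closed surface with $\sys(X)=L$ and let $\gamma$ be a systole. Each component of the surface obtained by cutting $X$ along $\gamma$ is an $L$--piece.
\end{proposition}

\begin{proof}
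Only (c) needs proof. Join the endpoints of a returning arc $\alpha$ by an arc of $\gamma$ of length at most $L/2$. The resulting closed curve is essential in $X$, since otherwise two different geodesic paths would be homotopic with fixed endpoints. So its length is at least $L$, and $\alpha$ has length at least $L/2$.
\end{proof}

\begin{proposition}\label{P3.3}
Let $Y$ be the closed hyperbolic surface obtained by gluing an $L$--cap to each boundary component of an $L$--piece $P$. Then $\sys(Y)=L$.
\end{proposition}

\begin{proof}
The components of $\partial P$ have length $L$. Let $\delta$ be a closed geodesic of $Y$. If $\delta$ lies in $P$ or in a cap, its length is at least $L$ by (b). Otherwise $\delta$ crosses $\partial P$ transversally and is divided into arcs that lie alternately in $P$ and in the caps. Each arc in a cap is a returning arc. If there is only one arc in a cap, then the other arc of $\delta$ is a returning arc of $P$. In every case $\delta$ contains two returning arcs, and (c) applies.
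\end{proof}

Our aim now is to construct caps. Every hyperbolic Riemann surface will carry its complete metric of curvature $-1$. By the Schwarz lemma, holomorphic maps do not increase lengths, and holomorphic coverings are local isometries. The annulus $\{a<|z|<b\}$ has the circle $|z|=\sqrt{ab}$ as core geodesic, of length $2\pi^2/\log(b/a)$. Finally, suppose that an annulus has core of length $\ell_0$, and that a closed curve of length $\ell$ is homotopic to the core and passes through a point at distance $t$ from it. The formula for the displacement of a hyperbolic isometry gives
\begin{equation}\label{Eq3.1}
\sinh(\ell/2)\geq \cosh t\,\sinh(\ell_0/2).
\end{equation}

Let $L\geq 24$ and let $W=\Lambda\backslash{\ma D}$ be a closed surface of genus $h$ with $\sys(W)\geq L$, where ${\ma D}$ is the unit disk. Put
\[
\rho:=\log L+2,\qquad b:=\tanh(L/4),\qquad \eta:=\log(1/b).
\]
Then $\rho<L/4$ and $\eta\leq 3e^{-L/2}$. The set $U:=\{|z|<b\}$ is the ball of radius $L/2$ about $0$, and its translates under $\Lambda$ are pairwise disjoint. For $0<a<b$ define
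\[
D_a:=\{|z|\leq a\},\qquad \Omega_a:={\ma D}\setminus\Lambda D_a,\qquad
W_a:=\Lambda\backslash\Omega_a.
\]
Thus $W_a$ is $W$ with a closed disk removed, $\Omega_a\to W_a$ is a covering, and
\begin{equation}\label{Eq3.2}
A_a:=\{a<|z|<b\}\subseteq\Omega_a\subseteq A'_a:=\{a<|z|<1\}\subseteq{\ma D}.
\end{equation}

Let $\ell(a)$ be the infimum of the lengths of the closed curves of $W_a$ that are freely homotopic to the image of the core of $A_a$. Such curves lift to closed curves of $\Omega_a$ homotopic to that core. From (\ref{Eq3.2}) we get
\begin{equation}\label{Eq3.3}
\frac{2\pi^2}{\log(1/a)}\leq \ell(a)\leq\frac{2\pi^2}{\log(b/a)}.
\end{equation}
In particular $\ell(a)>0$. Hence the end of $W_a$ is a funnel, bounded by a simple closed geodesic $\beta$ of length $\ell(a)$.

The function $\ell(a)$ is continuous. Indeed, let $\kappa:=\log(b/a')/\log(b/a)$. The map $re^{i\theta}\mapsto b(r/b)^{\kappa}e^{i\theta}$ from $A_a$ onto $A_{a'}$, extended by the identity, gives a quasiconformal homeomorphism $W_a\to W_{a'}$ with dilatation $\max\{\kappa,1/\kappa\}$. It lifts to the annular coverings associated to the end, whose moduli are proportional to $1/\ell(a)$ and $1/\ell(a')$. So $\ell(a)/\ell(a')$ lies between $\kappa$ and $1/\kappa$.

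By (\ref{Eq3.3}), $\ell(a)\to 0$ as $a\to 0$, and $\ell(a)\geq L$ for $a=e^{-2\pi^2/L}<b$. We may therefore fix $a$ with $\ell(a)=L$. Let $Z$ be the compact surface obtained from $W_a$ by removing the funnel. It has genus $h$, and its boundary $\beta$ has length $L$.

Next we locate $\beta$. Write $u:=\log(1/a)$. By (\ref{Eq3.3}),
\[
\frac{2\pi^2}{L}\leq u\leq\frac{2\pi^2}{L}+\eta,
\]
so the core of $A'_a$ has length $2\pi^2/u\geq L-L^2\eta/(2\pi^2)\geq L-1$. Let $\tilde\beta\subseteq\Omega_a$ be the closed lift of $\beta$ homotopic to the core of $A_a$. Its length in $A'_a$ is at most $L$. By (\ref{Eq3.1}), the distance $t$ in $A'_a$ from any point of $\tilde\beta$ to the circle $|z|=\sqrt a$ satisfies
\[
\cosh t\leq\frac{\sinh(L/2)}{\sinh((L-1)/2)}<2.
\]
Thus $t<2$, and the distance in ${\ma D}$ is no larger. The circle $|z|=\sqrt a$ has radius
\[
\log\coth(u/4)\leq\log(1+4/u)\leq\log L
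\]
in ${\ma D}$. Consequently
\begin{equation}\label{Eq3.4}
d_{\ma D}(0,z)\leq\rho\quad\text{for all } z\in\tilde\beta\cup D_a.
\end{equation}
In particular $\tilde\beta\subseteq A_a$. Since $\tilde\beta$ winds once around $0$, it generates $\pi_1(A_a)$.

We check condition (b) for $Z$. Suppose that $\delta$ is a closed geodesic of $Z$ of length less than $L$. Its length in $W$ is also less than $L$, so $\delta$ is null--homotopic in $W$. Hence it lifts to a closed geodesic $\tilde\delta$ of $\Omega_a$, whose length in ${\ma D}$ is less than $L$. Choose two points $z_1,z_2$ dividing $\tilde\delta$ into arcs of equal length in ${\ma D}$, and let $z_0$ be their midpoint in ${\ma D}$. By the convexity of the distance, each $z\in\tilde\delta$ satisfies
\[
d_{\ma D}(z,z_0)\leq\tfrac12\big(d_{\ma D}(z,z_1)+d_{\ma D}(z,z_2)\big)<L/4.
\]
So $\tilde\delta$ lies in an open ball $V$ of ${\ma D}$ of radius $L/4$.

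By (\ref{Eq3.4}), two different translates of $D_a$ are at distance at least $L-2\rho>L/2$. Thus $V$ meets at most one of them. It follows that $V\cap\Omega_a$ is either simply connected or an annulus surrounding one translate of $D_a$. The first case is impossible, because a closed geodesic of $\Omega_a$ is essential. In the second case $\delta$ is a multiple of $\beta$ and has length at least $L$. This contradiction gives (b).

We check condition (c). Let $\alpha$ be a returning arc of $Z$. Lift it to a geodesic arc $\tilde\alpha$ of $\Omega_a$ that starts on $\tilde\beta$. It ends on $\sigma\tilde\beta$ for some $\sigma\in\Lambda$. Suppose that $\tilde\alpha\subseteq U$. Then $\sigma=1$ and $\tilde\alpha\subseteq A_a$. As $\tilde\beta$ generates $\pi_1(A_a)$, the arc $\tilde\alpha$ is homotopic with fixed endpoints to a geodesic path along $\tilde\beta$. By uniqueness $\tilde\alpha\subseteq\tilde\beta$, which is excluded.

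Hence $\tilde\alpha$ passes through a point $z\in\partial U$. This point lies in no translate of $U$, so $d_{\ma D}(z,0)$ and $d_{\ma D}(z,\sigma 0)$ are both at least $L/2$. By (\ref{Eq3.4}), the length of $\tilde\alpha$ in ${\ma D}$ is at least $L-2\rho>L/2$. Its length in $\Omega_a$ is no smaller, and (c) follows. This establishes

\begin{theorem}\label{T3.4}
Let $L\geq 24$. If there is a closed hyperbolic surface $W$ of genus $h$ with $\sys(W)\geq L$, then there is an $L$--cap of genus $h$.\hfill\qed
\end{theorem}

\section{General closed surfaces}\label{S4}

Let ${\mathcal S}_L$ be the set of the genera of the closed hyperbolic surfaces $W$ with $\sys(W)\geq L$.

\begin{lemma}\label{L4.1}
Let $L\geq 24$ and $h,h'\in{\mathcal S}_L$. Then $h+h'\in{\mathcal S}_L$ and $2h-1\in{\mathcal S}_L$.
\end{lemma}

\begin{proof}
For $h+h'$, glue the two caps given by Theorem \ref{T3.4} and apply Proposition \ref{P3.3}. For $2h-1$, take a connected unramified double covering.
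\end{proof}

\subsection{Caps of prescribed genus}\label{S4.1}

We need two results from additive number theory. Let $f(x):=(x^3-x)/6$ and let $r(n)$ be the number of solutions of $n=f(p_1)+\cdots+f(p_9)$ in primes. Hua's asymptotic formula \cite[Chapter VII, Theorem 11]{Hua65} applies to integer--valued polynomials of degree $k$ with $2^k+1$ summands. For our $f$ it reads
\[
r(n)=\big(C_2\,{\mathfrak S}(n)+o(1)\big)\frac{n^2}{(\log n)^9},
\]
where the singular series ${\mathfrak S}(n)$ converges absolutely and is bounded independently of $n$. We use only the consequence
\begin{equation}\label{Eq4.1}
r(n)\ll n^2/(\log n)^9.
\end{equation}

The second result is due to P. Erd\H{o}s and R.L. Graham \cite[Theorem 1]{ErdGra72}. If $a_1<\cdots<a_k$, $k\geq 2$, are positive integers with greatest common divisor $1$, then every integer greater than $2a_{k-1}\lfloor a_k/k\rfloor-a_k$ is a linear combination of them with nonnegative integer coefficients. In particular this holds for every integer greater than $2a_k^2/k$.

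Let $L$ be large and put $R:=e^{L/4}+1$. Let $p$ be a prime with $R\leq p\leq 2R$. By (\ref{Eq2.1}) and Proposition \ref{P2.1}, we have $\sys(X_p)\geq L$, and so $g_p=1+f(p)/2\in{\mathcal S}_L$. Let ${\mathcal A}$ be the set of all sums of nine such numbers $g_p$. By Lemma \ref{L4.1}, ${\mathcal A}\subseteq{\mathcal S}_L$.

There are $\gg (R/\log R)^9$ choices for the nine primes. For each choice, $n=\sum f(p_i)$ has order of magnitude $R^3$. By (\ref{Eq4.1}), each element of ${\mathcal A}$ arises from $\ll R^6/(\log R)^9$ choices. Therefore
\[
|{\mathcal A}|\gg R^3\quad\text{and}\quad\max{\mathcal A}\ll R^3.
\]

Take $h_0\in{\mathcal A}$. The set ${\mathcal A}\cup\{2h_0-1\}$ is contained in ${\mathcal S}_L$, satisfies the same two estimates, and has greatest common divisor $1$. By the theorem of Erd\H{o}s and Graham and Lemma \ref{L4.1}, ${\mathcal S}_L$ contains every integer greater than an absolute constant times $R^3$. Since ${\mathcal S}_L\supseteq{\mathcal S}_{L'}$ for $L\leq L'$, the conclusion extends to all $L\geq 24$ after enlarging the constant. Together with Theorem \ref{T3.4}, this yields

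\begin{theorem}\label{T4.2}
There is a constant $C_3\geq 1$ such that, for all $L\geq 24$ and all integers $h\geq C_3e^{3L/4}$, we have $h\in{\mathcal S}_L$ and there is an $L$--cap of genus $h$.\hfill\qed
\end{theorem}

\subsection{Change of genus}\label{S4.2}

Let $X$ be any closed surface of genus $g_X$ with $\sys(X)=L\geq 24$. Let $\gamma$ be a systole and suppose that $M$ systoles of $X$ are disjoint from $\gamma$. Cutting along $\gamma$ produces at most two components, so one of them, say $P$, contains at least $M/2$ of these systoles. By Proposition \ref{P3.2}, $P$ is an $L$--piece. It has genus $g'\leq g_X$ and $j$ boundary components, where $j\in\{1,2\}$.

Let $g\geq g_X+3C_3e^{3L/4}$. We can write $g-g'$ as a sum of $j$ integers $h_i$ with
\begin{equation}\label{Eq4.2}
h_i\geq (g-g_X)/3\geq C_3e^{3L/4}.
\end{equation}
By Theorem \ref{T4.2} there are $L$--caps of genera $h_i$. Gluing them to $P$ gives a closed surface $Y$ of genus $g$, and $\sys(Y)=L$ by Proposition \ref{P3.3}. The metric of $P$ has not been modified, so every systole of $X$ contained in $P$ is a systole of $Y$. We conclude

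\begin{theorem}\label{T4.3}
Let $X$ be a closed hyperbolic surface of genus $g_X$ with $\sys(X)=L\geq 24$, having $M$ systoles disjoint from a given systole. For every integer $g\geq g_X+3C_3e^{3L/4}$ there is a closed hyperbolic surface $Y$ of genus $g$ with $\sys(Y)=L$ and $\kiss(Y)\geq M/2$.\hfill\qed
\end{theorem}

It remains to put together Theorems \ref{T2.2} and \ref{T4.3}. Given a large integer $g$, define $T$ by $(1+3C_3)(2T)^3=g$, and let $N$ be as in Theorem \ref{T2.2}. Then $L_N\geq 24$, and by (\ref{Eq2.1}) and Proposition \ref{P2.1},
\[
g_N+3C_3e^{3L_N/4}\leq(1+3C_3)N^3\leq g.
\]
By Lemma \ref{L2.4}, the proportion of the systoles of $X_N$ that meet a given one is $O((\log N)^2/N^3)$. So at least half of them are disjoint from it. Theorem \ref{T4.3} gives a surface $Y$ of genus $g$ with
\[
\sys(Y)=L_N\quad\text{and}\quad\kiss(Y)\geq\frac{N^4}{96\log N}.
\]
Here $N$ lies between two constant multiples of $g^{1/3}$. The finitely many remaining genera are covered by adjusting the constants. We have reached our main result.

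\begin{theorem}\label{T4.4}
There are absolute constants $c,C>0$ such that for every integer $g\geq 2$ there is a closed hyperbolic surface $Y$ of genus $g$ with
\[
\kiss(Y)\geq c\,\frac{g^{4/3}}{\log g}\quad\text{and}\quad
\Big|\sys(Y)-\frac43\log g\Big|\leq C.
\]
In particular $\liminf_{g\to\infty}\log K(g)/\log g\geq 4/3$.\hfill\qed
\end{theorem}

\section{Applications}\label{S5}

We give two extensions of Theorem \ref{T4.4}. In the first one we change the piece, and in the second one we change a cap.

\subsection{Systole of prescribed size}\label{S5.1}

Parlier's upper bound has the more precise form $\kiss(Y)\ll ge^{L/2}/L$, where $L=\sys(Y)$ \cite{Par13}. We obtain a lower bound of the same shape, with $e^{L/4}$ in place of $e^{L/2}$.

Let $\lambda$ be large and let $N$ be given by Theorem \ref{T2.2} for $T=e^{\lambda/4}$. Put $L:=L_N$. By (\ref{Eq2.1}), $|L-\lambda|\leq 3$. Let $g\geq 48C_3e^{3\lambda/4}$, so that $3C_3N^3\leq g/2$.

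Let $\nu$ be a shortest closed curve of $X_N$ with nonzero class in $H_1(X_N,{\ma Z}/2{\ma Z})$, and let $\ell\geq L$ be its length. The distance in $X_N$ between two points of $\nu$ equals their distance along $\nu$. Otherwise a shorter path would divide $\nu$ into two shorter closed curves, one of them with nonzero class. Hence $\nu$ is a simple nonseparating geodesic, and it contains $\lfloor\ell/L\rfloor$ points at mutual distance at least $L$.

The open balls of radius $L/2$ about these points are embedded and disjoint, and each one has area $\pi(N^2-4)$. The area of $X_N$ is at most $2\pi N^3/3$. Thus $\ell\leq 3LN$. By Lemma \ref{L2.4}, for $\lambda$ large at most a quarter of the systoles meet $\nu$. Fix a systole $\gamma$ disjoint from $\nu$. By the same lemma, at least half of the systoles are disjoint from $\nu\cup\gamma$.

Let $k:=\lfloor g/N^3\rfloor\geq g/(2N^3)$. Cut $k$ copies of $X_N$ along $\nu$ and join them cyclically. This gives an unramified covering $X$ of $X_N$ of genus $1+kd_N/6\leq g/2$. Each systole disjoint from $\nu$ has $k$ closed lifts. Therefore $\sys(X)=L$, and at least $k\kiss(X_N)/2$ systoles of $X$ are disjoint from a fixed lift of $\gamma$. Theorem \ref{T4.3} applies and gives a surface of genus $g$ with at least
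\[
\frac k4\kiss(X_N)\geq\frac{gN}{192\log N}
\]
systoles. Since $N\geq e^{L/4}$ and $\log N\leq L$, we obtain

\begin{theorem}\label{T5.1}
There is a constant $C_4$ such that for all $g$ and $\lambda$ with $C_4\leq\lambda\leq\frac43\log g-C_4$ there is a closed hyperbolic surface $Y$ of genus $g$ for which $L=\sys(Y)$ satisfies
\[
|L-\lambda|\leq 3\quad\text{and}\quad \kiss(Y)\geq\frac{g\,e^{L/4}}{192\,L}.
\]
\hfill\qed
\end{theorem}

\subsection{Surfaces with cusps}\label{S5.2}

For a complete hyperbolic surface of finite area, $\sys$ and $\kiss$ are again defined by means of the shortest closed geodesics. Let $g$ be large and $0\leq n\leq g^{1/3}$. We keep $N$, $L=L_N$, the piece $P$ and the integers $h_i$ from the proof of Theorem \ref{T4.4}. There $N^3\leq g/4$, so $e^{L/2}\leq(g/4)^{2/3}$, and $h_1\geq g/4$ by (\ref{Eq4.2}).

Let $W=\Lambda\backslash{\ma D}$ have genus $h_1$ and $\sys(W)\geq L$, and let $w\in W$ be the image of $0$. A ball of radius $t$ has area at most $\pi e^t$. For $g$ large,
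\[
\pi e^{L/2+\rho}+n\pi e^{L/2}\leq\pi (g/4)^{2/3}\big(e^2L+g^{1/3}\big)<4\pi(h_1-1).
\]
So we can choose, one after another, $n$ points of $W$ at mutual distance at least $L/2$ and at distance at least $L/2+\rho$ from $w$. Let $E\subseteq{\ma D}$ be their inverse image.

We repeat the construction of Section \ref{S3} with $\Omega_a:={\ma D}\setminus(\Lambda D_a\cup E)$. Since $E$ is disjoint from $\Lambda U$, the inclusions (\ref{Eq3.2}) still hold. The choice of $a$, the estimate (\ref{Eq3.4}) and the proof of (c) are then unchanged.

In the proof of (b) there is one new case, in which the open ball $V$ of radius $L/4$ contains a point of $E$. This point is at distance at least $L/2$ from the rest of $E$ and from $\Lambda D_a$. Hence $V\cap\Omega_a$ is a punctured disk. A closed curve in it is either trivial or homotopic into a cusp of $\Omega_a$, so it cannot be a closed geodesic.

The result is a surface $Z$ of genus $h_1$, with $n$ cusps and one boundary geodesic, that satisfies (a), (b) and (c). The proof of Proposition \ref{P3.3} uses only these three conditions, so we may use $Z$ in place of the first cap. This gives

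\begin{theorem}\label{T5.2}
There is $c>0$ such that for every sufficiently large $g$ and every integer $n$ with $0\leq n\leq g^{1/3}$ there is a complete hyperbolic surface of finite area, of genus $g$ and with $n$ cusps, having at least $cg^{4/3}/\log g$ systoles.\hfill\qed
\end{theorem}

\begin{thebibliography}{xx}

\bibitem{Bro99} Brooks, Robert, Platonic surfaces,
Comment. Math. Helv. 74 (1999) 156--170.

\bibitem{Bus92} Buser, Peter, Geometry and spectra of compact Riemann surfaces,
Progress in Mathematics, 106, Birkh\"auser, Boston, MA, 1992.

\bibitem{BusSar94} Buser, Peter; Sarnak, Peter, On the period matrix of a Riemann
surface of large genus, Invent. Math. 117 (1994) 27--56.

\bibitem{DFM24} D\'oria, Cayo; Freire, Emanoel M. S.; Murillo, Plinio G. P.,
Hyperbolic manifolds with a large number of systoles,
Trans. Amer. Math. Soc. 377 (2024) 1247--1271.

\bibitem{ErdGra72} Erd\H{o}s, Paul; Graham, Ronald L., On a linear diophantine
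problem of Frobenius, Acta Arith. 21 (1972) 399--408.

\bibitem{FanPar15} Fanoni, Federica; Parlier, Hugo, Systoles and kissing numbers of
finite area hyperbolic surfaces, Algebr. Geom. Topol. 15 (2015) 3409--3433.

\bibitem{ForPet22} Fortier Bourque, Maxime; Petri, Bram, Kissing numbers of closed
hyperbolic manifolds, Amer. J. Math. 144 (2022) 1067--1085.

\bibitem{Hej83} Hejhal, Dennis A., The Selberg trace formula for
$\operatorname{PSL}(2,{\ma R})$, Vols. 1 and 2, Lecture Notes in Mathematics,
548 and 1001, Springer-Verlag, Berlin, 1976 and 1983.

\bibitem{Hua65} Hua, Loo Keng, Additive theory of prime numbers, Translations of
Mathematical Monographs, 13, American Mathematical Society, Providence, RI, 1965.

\bibitem{KatSab25} Katz, Mikhail G.; Sabourau, St\'ephane, Logarithmic systolic
growth for hyperbolic surfaces in every genus,
Proc. Amer. Math. Soc. 153 (2025) 325--330.

\bibitem{KSV07} Katz, Mikhail G.; Schaps, Mary; Vishne, Uzi, Logarithmic growth of
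systole of arithmetic Riemann surfaces along congruence subgroups,
J. Differential Geom. 76 (2007) 399--422.

\bibitem{LiuPet23} Liu, Mingkun; Petri, Bram, Random surfaces with large systoles,
arXiv:2312.11428.

\bibitem{Par13} Parlier, Hugo, Kissing numbers for surfaces,
J. Topol. 6 (2013) 777--791.

\bibitem{Sch93} Schmutz, Paul, Riemann surfaces with shortest geodesic of maximal
length, Geom. Funct. Anal. 3 (1993) 564--631.

\bibitem{Sch97} Schmutz Schaller, Paul, Extremal Riemann surfaces with a large number
of systoles, in Extremal Riemann surfaces, Contemporary Mathematics, 201,
American Mathematical Society, Providence, RI, 1997, 9--19.

\bibitem{Voi21} Voight, John, Quaternion algebras, Graduate Texts in Mathematics,
288, Springer, Cham, 2021.

\end{thebibliography}

\end{document}
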